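# EMPIRICAL BAYES DECISIONS ABOUT NORMAL MEANS UNDER AN ARBITRARY LOSS

Claude

*Autonomous unpublished manuscript*

We study compound decisions about $n$ normal means under an arbitrary loss. We propose a hedged version of the general maximum likelihood empirical Bayes (GMLEB) method, which minimizes the largest regret over the priors near the generalized maximum likelihood estimator (MLE). For every loss and every mean vector, its regret is at most $1+o(1)$ times the local minimax regret with $n/(\log n)^{27}$ observations, up to a remainder smaller than any power of $1/n$. Neither smoothness of the loss nor a moment condition on the means is needed. The proof shows that the generalized MLE estimates the root marginal density uniformly at a nearly parametric rate for all mean vectors. For bounded means and the loss $|a-\theta|^q$, the minimax regret is $n^{-q/(2q-2)+o(1)}$ if $q$ is even, and of exact order $(\log\log n/\log n)^q$ otherwise. A convex location loss admits a polynomial rate if and only if it extends to an entire function of finite order.

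*Key words and phrases.* Compound decision, empirical Bayes, generalized MLE, minimax regret, robust Bayes.

**1. Introduction.** Suppose that an action must be taken for each of $n$ unknown means, each observed once with standard normal noise. Robbins [20, 21] proposed to compare a procedure with an oracle who knows the empirical distribution of the means and applies the corresponding Bayes rule to each observation. The difference in average risk is the regret. He posed the problem for an arbitrary loss, as testing, selection, interval reporting and quantile estimation require.

Earlier work falls into three groups. The first allows losses other than squared error. It provides consistency [21], and rates when the parameter takes finitely many values [7, 22] or the loss has a special form [12]. It does not say how fast the regret can decrease for a given loss, or which procedure attains that rate.

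The second group concerns squared error. Jiang and Zhang [11] inserted the generalized MLE [14] of the prior into the Bayes rule. They proved that this GMLEB estimator has nearly parametric regret for light-tailed means. For i.i.d. bounded means, the optimal order $n^{-1}(\log n/\log\log n)^2$ was determined in [4, 19], and the constrained MLE attains it [9]. Functions of the mean under squared error are treated in [13]. All these arguments use the explicit form of a posterior mean. Is the small regret a property of empirical Bayes, or a property of the loss?

The third group replaces one prior by a set of priors. Minimax regret over such a set is a classical robust Bayes criterion [1]. Confidence sets for the prior are used for inference in [10], and decisions based on set estimates are discussed in [18]. These methods are safe by construction, but how much efficiency do they give up?

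This paper answers these questions in the normal model. We place a ball around the generalized MLE and use the minimax regret rule over the ball. The ball does not depend on the loss. We prove that this method is locally optimal for every loss and at every configuration of the means, up to a logarithmic factor in the sample size. The difficulty of each problem is thereby reduced to a deterministic quantity. Evaluating it shows that squared error is the only power loss with nearly parametric regret. We also show that no estimate of the prior can serve all losses through plug-in.

The main technical device is a localization of normal mixtures by wide Gaussian windows. It removes the tail conditions of [11, 24] from the analysis of the generalized MLE, and it lets us assemble least favorable priors from independent local pieces. Describing a rate by a modulus follows Donoho and Liu [5], and the lower bound builds on the methods of Le Cam and Assouad. The explicit rates use moment matching as in [3, 16, 23]. A distinction between even and other powers was found for the estimation of norms in [16].

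Section 2 states the results, and Section 3 develops the localization. Section 4 proves the oracle inequality and Section 5 the matching lower bound. Section 6 discusses limitations. The explicit rates are derived in the Appendix.

**2. Formulation and summary of the main results.** Let $X_i\sim N(\theta_i,1)$, $i\le n$, be independent. The vector $\boldsymbol\theta\in\Theta^n$ is deterministic, and $\Theta\subseteq\mathbb R$ is a given nonempty Borel set, possibly $\mathbb R$. Let $G_n=G_{n,\boldsymbol\theta}$ be the empirical distribution of the means, and let $\mathscr G$ be the set of distributions on $\Theta$. With $\varphi$ the standard normal density and $\mu$ a finite signed measure, put
$$f_\mu(x)=\int\varphi(x-\theta)\mu(d\theta),\qquad F_\mu(I)=\int_I f_\mu .$$

Throughout, $\lambda=\log n$ and $n$ exceeds a universal constant. The positive constants $C,c$ may change between appearances. They are universal except in Remark 1, Section 2.5 and the Appendix. We write $\eta_n$ for any bound of the form $Ce^{-c\lambda^2}$ and call such a quantity *negligible*. It stays negligible when multiplied by a fixed power of $n$.

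2.1. *Compound decisions.* The action space $A$ is a compact metric space. The loss may depend on the observation. It is Borel, lower semicontinuous in $a$, and satisfies
$$0\le L(a,x,\theta)\le e^{|x-\theta|}. \tag{2.1}$$
Nothing else is assumed, and $(\Theta,A,L)$ may depend on $n$. Define
$$h(a,x;\mu)=\int L(a,x,\theta)\varphi(x-\theta)\mu(d\theta),\qquad r(a,x;\mu)=h(a,x;\mu)-\min_{a'}h(a',x;\mu).$$
A rule $t$ is a Markov kernel from $\mathbb R$ to $A$. Its risk under a prior $G$ is $R(t,G)=\iint h(a,x;G)\,t(da|x)\,dx\le3$. A Borel minimizer $t_G^*(x)$ of $h(\cdot,x;G)$ exists [2]. With $R^*(G)=R(t_G^*,G)$, the regret of $t$ is
$$r(t,G)=R(t,G)-R^*(G)=\iint r(a,x;G)\,t(da|x)\,dx .$$

A procedure $\mathbf a=(a_1,\dots,a_n)$ is any randomized function of all the data. Its regret is
$$r_{n,\boldsymbol\theta}(\mathbf a)=\frac1n\sum_{i=1}^nE_{\boldsymbol\theta}L(a_i,X_i,\theta_i)-R^*(G_{n,\boldsymbol\theta}). \tag{2.2}$$

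REMARK 1. The losses $|a-\theta|^q$ on the whole line are covered. Projecting an action onto $[x-n,x+n]$ increases the risk by a negligible amount at most. After writing $a=x+na'$ with $|a'|\le1$ and dividing the loss by $C_qn^q$, we obtain (2.1). Undoing this scaling affects only the negligible terms below.

2.2. *The hedged GMLEB.* For finite measures $P,Q$ and priors $G,H$, let
$$D(P,Q)=\sup_{I}\big|\sqrt{P(I)}-\sqrt{Q(I)}\big|,\qquad d(G,H)=D(F_G,F_H),$$
where $I$ ranges over all intervals. The ball $\mathscr B(G,\varepsilon)=\{H\in\mathscr G:d(G,H)\le\varepsilon\}$ is defined by linear constraints on $H$, so it is convex. Put
$$\Gamma(G,\varepsilon)=\min_t\sup_{H\in\mathscr B(G,\varepsilon)}r(t,H). \tag{2.3}$$
The rules form a convex set, compact in a topology that makes each $R(\cdot,H)$ lower semicontinuous [15]. Hence the minimum is attained, and the minimax theorem [6] gives
$$\Gamma(G,\varepsilon)=\sup_\Pi\Big\{R^*\Big(\int H\,\Pi(dH)\Big)-\int R^*(H)\,\Pi(dH)\Big\}, \tag{2.4}$$
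where $\Pi$ ranges over finitely supported distributions on the ball. Thus $\Gamma$ is the largest gap in Jensen's inequality for $R^*$ over the ball.

The generalized MLE $\widehat G$ maximizes $\prod_if_G(X_i)$ over all distributions on $\mathbb R$. The *hedged GMLEB* $\widehat{\mathbf a}$ is defined as follows, with $\varepsilon_n=\lambda^5/\sqrt n$.

1. Split the indices uniformly at random into halves of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$.
2. From each half compute $\widehat G$ and a rule attaining $\Gamma(\widehat G,\varepsilon_n)$. Any rule may be used if the ball is empty.
3. Apply this rule to each observation in the other half.

To ensure measurability, we first move $\widehat G$ by at most $1/n$ into a fixed countable $d$-dense set. One exists because $L_1(\mathbb R)$ is separable. Apart from the splitting and rounding, radius zero and $\Theta=\mathbb R$ give the GMLEB.

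2.3. *Adaptive optimality for every loss.* Our main result has two parts. The first is an oracle inequality.

THEOREM 1. *For every decision problem in Section 2.1 and every $\boldsymbol\theta\in\Theta^n$,*
$$r_{n,\boldsymbol\theta}(\widehat{\mathbf a})\le\Gamma\big(G_{n,\boldsymbol\theta},\,2\lambda^5/\sqrt n\big)+\eta_n .$$

The second shows that the same quantity limits every procedure. A procedure can be tailored to a single $\boldsymbol\theta$, so the appropriate benchmark is the local minimax regret
$$\mathscr R_n(G)=\inf_{\mathbf a}\sup\big\{r_{n,\boldsymbol\theta}(\mathbf a):\boldsymbol\theta\in\Theta^n,\ d(G_{n,\boldsymbol\theta},G)\le\lambda^2/\sqrt n\big\}. \tag{2.5}$$
The procedures in (2.5) may use the knowledge of $G$.

THEOREM 2. *For every decision problem in Section 2.1 and every $G\in\mathscr G$,*
$$\mathscr R_n(G)\ge(1-C/\lambda)\,\Gamma\big(G,\,\lambda^{-8}/\sqrt n\big)-\eta_n .$$

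For $m=\lfloor n/\lambda^{27}\rfloor$ we have $2\lambda^5/\sqrt n\le(\log m)^{-8}/\sqrt m$. The two theorems therefore yield
$$r_{n,\boldsymbol\theta}(\widehat{\mathbf a})\le\Big(1+\frac C{\log n}\Big)\mathscr R_m(G_{n,\boldsymbol\theta})+\eta_n\qquad\text{for all }L\text{ and all }\boldsymbol\theta\in\Theta^n. \tag{2.6}$$

2.4. *The generalized MLE and plug-in rules.* Theorem 1 rests on the following large deviation inequality, which places no condition on the means. Write $\Delta(G,H)=\sup_x|\sqrt{f_G(x)}-\sqrt{f_H(x)}|$.

THEOREM 3. *Let $\boldsymbol\theta\in\mathbb R^n$, and let $\widehat G$ be the generalized MLE from $X_1,\dots,X_n$. Outside an event of probability $\eta_n$,*
$$\Delta(\widehat G,G_n)\le C\lambda^4/\sqrt n,\qquad d(\widehat G,G_n)\le C\lambda^{9/2}/\sqrt n, \tag{2.7}$$
*and the squared error Bayes rules $t_G^*(x)=x+f_G'(x)/f_G(x)$ satisfy*
$$|t^*_{\widehat G}(X_i)-t^*_{G_n}(X_i)|\le\frac{C\lambda^5}{\sqrt{nf_{G_n}(X_i)}}\qquad\text{for all }i\le n. \tag{2.8}$$

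Thus the original GMLEB tracks the oracle in every coordinate, including coordinates selected after seeing the data. Its accuracy is governed by the local density of observations. For general losses, however, plug-in is not enough.

PROPOSITION 1. *Let $\Theta=[-1,1]$, and let $\widetilde G_1,\dots,\widetilde G_n$ be any randomized estimators of the prior, chosen without reference to the loss. There is a two-action problem, with a continuous loss in $[0,1]$, in which taking the $\widetilde G_i$-Bayes action at each $X_i$ has maximum regret at least $1/2$, while $\widehat{\mathbf a}$ has maximum regret at most $1/n+\eta_n$.*

PROOF. Let $\pi_i$ be the posterior computed from $\widetilde G_i$ and $X_i$. Choose $s\in\Theta$ that is not an atom of $\sum_iE_{\mathbf 0}\pi_i$. By absolute continuity, $\pi_i\{s\}=0$ almost surely under $\boldsymbol\theta=(s,\dots,s)$ as well. Let action $0$ have loss $1/n$, and let action $1$ have loss $(1-K|\theta-s|)_+$. For large $K$, each plug-in action equals $1$ with probability at least $0.9$ at this $\boldsymbol\theta$, so the regret is at least $0.9(1-1/n)$. The constant action $0$ shows that $\Gamma\le1/n$, and Theorem 1 applies. $\square$

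2.5. *Minimax regret for location losses.* Let $\Theta=A=[-M,M]$ and $L=\rho(a-\theta)$, and put $\mathscr R_n=\inf_{\mathbf a}\sup_{\boldsymbol\theta\in\Theta^n}r_{n,\boldsymbol\theta}(\mathbf a)$. Constants may now depend on $M$ and $\rho$. The next two theorems also hold with $\mathscr R_n$ replaced by the maximum regret of $\widehat{\mathbf a}$.

THEOREM 4. *Let $\rho(u)=|u|^q$ with $q>0$. If $q$ is an even integer, then*
$$\mathscr R_n=n^{-q/(2q-2)+o(1)}.$$
*For every other $q$,*
$$\mathscr R_n\asymp\Big(\frac{\log\log n}{\log n}\Big)^q .$$

THEOREM 5. *Let $\rho\ge0$ be convex on $\mathbb R$ and vanish exactly at $0$. Let $\omega$ be the order of the entire function that agrees with $\rho$ on $[-2M,2M]$, with $\omega=\infty$ if there is none. Let $\beta^*=\sup\{\beta\ge0:\mathscr R_n=O(n^{-\beta})\}$. Then $\beta^*>0$ if and only if $\omega<\infty$. If $\rho''>0$ on $[-2M,2M]$, then*
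$$\beta^*=\min(1,2/\omega).$$

The LINEX loss $e^u-u-1$ has exponent $1$, and $u^2+e^{u^4}-1$ has exponent $1/2$. The quantile losses, and even the real analytic loss $\log\cosh u$, admit no polynomial rate.

**3. Localization of normal mixtures.** We use two elementary facts repeatedly. For $s,t,\kappa\ge0$, up to a change of constant,
$$|s-t|\le C\kappa(\sqrt t+\kappa)\quad\Longleftrightarrow\quad|\sqrt s-\sqrt t|\le C\kappa. \tag{3.1}$$
Also, Minkowski's inequality and $F_G(I)=\int G(I-z)\varphi(z)\,dz$ give
$$\big|\sqrt{F_G(I)}-\sqrt{F_H(I)}\big|^2\le\int_I(\sqrt{f_G}-\sqrt{f_H})^2,\qquad d(G,H)\le D(G,H). \tag{3.2}$$

LEMMA 1. *Let $P$ be a distribution, $\widehat P$ a random measure and $\kappa\ge n^{-1/2}$. Suppose that each interval $I$ satisfies $|\widehat P(I)-P(I)|\le C\kappa(\sqrt{P(I)}+\kappa)$ with probability at least $1-\eta_n$. Then $D(\widehat P,P)\le C\kappa$ with probability at least $1-\eta_n$.*

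*This applies with $\kappa=\lambda/\sqrt n$ to the empirical distribution of at least $n/3$ variables that are either independent with average law $P$, or sampled without replacement from a population with empirical distribution $P$.*

PROOF. Consider the $O(n^2)$ intervals, of all types, whose endpoints are infinite or are quantiles of $P$ of orders $j/n$. They bracket every interval to within $P$-mass $2/n$. Apply (3.1) and a union bound. The last assertion follows from Bernstein's inequality, which remains valid without replacement [8]. $\square$

The next lemma extends closeness of two mixtures from the real line into the complex plane. We need the bound
$$|f_G'|/f_G\le\sqrt{2\log(1/f_G)} \tag{3.3}$$
from Lemma A.1 of [11].

LEMMA 2. *Let $G,H$ be distributions with $\Delta(G,H)\le\varepsilon$, where $1/n\le\varepsilon\le1$. Put $u=f_G-f_H$ and $w=\sqrt{f_G}+\varepsilon$.*

(i) *For real $x$ and complex $|z|\le1/\lambda$, $|u(x+z)|\le C\varepsilon w(x)$. In particular, $|u'|\le C\lambda\varepsilon w$.*

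(ii) *If $\Delta(G,H)=\varepsilon$ is attained at $x_0$, then $|u|\ge c\varepsilon w$ on $|x-x_0|\le c/\lambda$.*

*Consequently, $\Delta(G,H)\le C\sqrt\lambda\,d(G,H)+1/n$ for all $G,H$.*

PROOF. With $s=\sqrt{f_G}$, (3.3) gives $|s'|\le s\sqrt{\log(1/s)}\le\sqrt\lambda\,(s+1/n)$. Since $1/n\le w\le2$,
$$|\log w(x+t)-\log w(x)|\le\min(\sqrt\lambda|t|,2\lambda)\le2(\lambda|t|)^{2/3}. \tag{3.4}$$
We have $|u|\le2\varepsilon w$ on the real line and $|u(t+iy)|\le e^{y^2/2}$ everywhere. Fix $x$. The subharmonic function $V(z)=\log|u(x+z)/(2\varepsilon w(x))|$ is at most $2(\lambda|z|)^{2/3}$ for real $z$, and at most $2\lambda$ in the strip $0\le\operatorname{Im}z\le1$. The Phragmén–Lindelöf principle in this strip gives
$$V(z)\le4\operatorname{Re}(-i\lambda z)^{2/3}+2\lambda\operatorname{Im}z .$$
The right side is at most $6$ for $|z|\le1/\lambda$. Reflection and Cauchy's estimate prove (i).

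For (ii), $|u(x_0)|=\varepsilon(\sqrt{f_G}+\sqrt{f_H})(x_0)\ge\varepsilon w(x_0)/2$. Now use the derivative bound and (3.4). On the resulting interval $I$, the function $u$ has constant sign and $f_G,f_H\le Cw^2(x_0)$. Hence $d(G,H)\ge c\varepsilon\sqrt{|I|}$, which gives the last assertion. $\square$

We now show that multiplying a prior by a wide window nearly commutes with convolution. Set
$$\sigma=\lambda^4,\qquad T=\lambda^5,\qquad\gamma_y(\theta)=\exp\{-(\theta-y)^2/(2\sigma^2)\}.$$
For all $\theta$,
$$\varphi(x-\theta)\gamma_y(\theta)\le\exp\{-(x-y)^2/(2+2\sigma^2)\}. \tag{3.5}$$
On $|x-y|>T$ this bound is negligible, both pointwise and after integration.

LEMMA 3. *In the setting of Lemma 2, let $\gamma=\gamma_y$, $|x-y|\le T$ and $\alpha(x)=(\lambda/\sigma)(1+|x-y|/\sigma)$, so that $\alpha\le2\lambda^{-2}$. Then, at $x$,*
$$|f_{\gamma(G-H)}-\gamma u|\le C\alpha\gamma\varepsilon w, \tag{3.6}$$
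$$|f_{\gamma(G-H)}-\gamma u|\le\gamma\{C\alpha(f_G+f_H)+\eta_n\}. \tag{3.7}$$

PROOF. With $\beta=(x-y)/\sigma^2$,
$$\gamma(\theta)/\gamma(x)=\exp\{-\beta(\theta-x)-(\theta-x)^2/(2\sigma^2)\}.$$
For $|\theta-x|\le\lambda$ the exponent is at most $\alpha$ in absolute value. The other $\theta$ contribute negligibly after multiplication by $\varphi(x-\theta)$. This proves (3.7).

Let $Z=-\beta+iS$ with $S\sim N(0,\sigma^{-2})$. The ratio above equals $Ee^{Z(\theta-x)}$, and $\varphi(x-\theta)e^{Z(\theta-x)}=e^{Z^2/2}\varphi(x+Z-\theta)$. Therefore
$$f_{\gamma(G-H)}(x)=\gamma(x)\,E\,e^{Z^2/2}u(x+Z).$$
When $|Z|\le1/\lambda$, Lemma 2 and the Schwarz lemma give $|e^{Z^2/2}u(x+Z)-u(x)|\le C\lambda|Z|\varepsilon w(x)$. Moreover, $\lambda E|Z|\le\alpha$. The difference is always bounded by $C$, and $P(|Z|>1/\lambda)\le\eta_n\le\alpha\varepsilon w$. This proves (3.6). $\square$

**4. An oracle inequality for the hedged GMLEB.**

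4.1. *A large deviation inequality for the generalized MLE.* Let $P_n$ be the empirical distribution of the observations, $f=f_{G_n}$ and $g=f_{\widehat G}$. The first order conditions for the MLE [17] are
$$P_n\{\varphi(\cdot-\theta)/g\}\le1\ \text{ for all }\theta,\quad\text{with equality on the support of }\widehat G. \tag{4.1}$$
Taking $\theta=X_i$ gives $g(X_i)\ge\varphi(0)/n$. The equality then shows that each support point is within $\sqrt{2\lambda}$ of an observation. We shall integrate (4.1) against a window placed where the error is largest.

PROOF OF THEOREM 3. *Step 1: a local score inequality.* We may assume that $\max_i|X_i-\theta_i|\le\lambda$ and that $\Delta=\Delta(G_n,\widehat G)\ge n^{-1/2}$. Let $\Delta$ be attained at $x_0$. One of $f(x_0)$ and $g(x_0)$ is at least $1/n$, so $x_0$ is within $2\lambda$ of some $y\in\{\theta_1,\dots,\theta_n\}$. Put $\gamma=\gamma_y$ and
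$$u=f-g,\qquad s=f+g,\qquad v=f_{\gamma(G_n-\widehat G)},\qquad\zeta=v-\gamma u .$$
Integrating (4.1) against $\gamma G_n$ and $\gamma\widehat G$ gives $P_n(v/g)\le\int v$. Define
$$\psi=\min\Big\{\frac v{\max(g,n^{-4})},\,2\gamma\Big\}\,1\{|x-y|\le T\}.$$
Since $v\ge-g$, we have $-1\le\psi\le2$. By (3.5) and the lower bound on $g(X_i)$,
$$P_n\psi\le\int_{|x-y|\le T}v+\eta_n. \tag{4.2}$$

*Step 2: the mean and variance of $\psi$.* Let $W=\{|x-y|\le T,\ s\ge n^{-3}\}$ and $Q=\int_W\gamma u^2/s$. Apply Lemmas 2 and 3 with $G=G_n$, $H=\widehat G$ and $\varepsilon=\Delta$. The interval in Lemma 2(ii) lies in $W$, and on it $\gamma\ge1/2$ and $s\le2w^2$. Thus
$$Q\ge c\Delta^2/\lambda. \tag{4.3}$$
On $W$, (3.7) gives $|\zeta|\le C\alpha\gamma s\le\gamma s/2$. Using this where $s\le\Delta^2$ and (3.6) elsewhere, we get $|\zeta|\le C\alpha\gamma\Delta\sqrt s$. Hence
$$\int_W\frac{\zeta^2}{\gamma s}\le C\Delta^2\int\alpha^2\gamma\le\frac{C\Delta^2\lambda^2}\sigma\le\frac{CQ}\lambda. \tag{4.4}$$

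We claim that on $W$
$$f\psi-v\ge\frac{\gamma u^2}{2s}-\frac{4\zeta^2}{\gamma s},\qquad f\psi^2\le128\Big(\frac{\gamma u^2}s+\frac{\zeta^2}{\gamma s}\Big). \tag{4.5}$$
Suppose first that $v\le2\gamma\max(g,n^{-4})$. Since $v\ge\gamma(s/2-2g)$ and $s\ge n^{-3}$, this forces $g\ge s/8$ and $\psi=v/g$. Then $f\psi-v=(\gamma u^2+u\zeta)/g$ and $f\psi^2\le64v^2/s$, which give (4.5). Otherwise $\psi=2\gamma$, so $f\psi-v=\gamma s-\zeta\ge\gamma s/2$. In this case $u+s/2\ge2g=s-u$, so $u\ge s/4$ and $f\psi^2\le64\gamma u^2/s$. This proves the claim.

The rest of the window contributes at most $CTn^{-3}$ to each integral. By (4.2)–(4.5),
$$\int f\psi-P_n\psi\ge Q/3,\qquad\int f\psi^2\le CQ. \tag{4.6}$$

*Step 3: uniform deviations.* The Taylor coefficients of $f_\mu$ at any real point are bounded by $1$ for every subprobability $\mu$, by Cauchy's estimate. On each unit interval, truncate the expansion about the midpoint at degree $C\lambda$ and round the coefficients. This approximates all such $f_\mu$ on the window to within $n^{-10}$, using at most $\exp(CT\lambda^2)$ functions.

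For fixed $y$, $\psi$ is a $Cn^8$-Lipschitz function of $(f_{\gamma\widehat G},g)$. There are at most $n$ choices of $y$. So the deterministic class of all possible $\psi$ has a uniform $1/n$-net of logarithmic size at most $C\lambda^7$. By Bernstein's inequality, with probability at least $1-\eta_n$, every member satisfies
$$\int f\psi-P_n\psi\le C\Big(\frac{\lambda^7}n\int f\psi^2\Big)^{1/2}+\frac{C\lambda^7}n .$$
With (4.6), this gives $Q\le C\lambda^7/n$. Now (4.3) proves the first bound in (2.7).

*Step 4: intervals.* Let $\kappa=\lambda^{9/2}/\sqrt n$. By Lemma 1 we may assume $D(P_n,F_{G_n})\le C\lambda/\sqrt n$. By (3.2), $|\sqrt{F_{\widehat G}(J)}-\sqrt{P_n(J)}|\le C\kappa$ for all intervals $J$ of length at most $4\lambda$.

For a longer interval $I$, let $I'$ consist of its points farther than $\lambda$ from $I^c$, and let $E$ consist of its points within $2\lambda$ of $I^c$. Let $\pi(x)$ be the posterior probability of $I'$ under $\widehat G$. By (4.1), $P_n\pi=\widehat G(I')=\int\pi g$, so
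$$F_{\widehat G}(I)-P_n(I)=\int(1_I-\pi)\,d(F_{\widehat G}-P_n).$$
Outside $E$ we have $|1_I-\pi|g\le\int_{|\theta-x|\ge\lambda}\varphi(x-\theta)\widehat G(d\theta)$. Since $g(X_i)\ge\varphi(0)/n$, that region contributes negligibly. The set $E$ consists of at most two short intervals, and $\pi$ is a difference of two monotone functions with values in $[0,1]$. So $E$ contributes at most
$$C\sup_{J\subseteq E}|F_{\widehat G}(J)-P_n(J)|\le C\kappa(\sqrt{P_n(I)}+\kappa).$$
By (3.1), $D(F_{\widehat G},P_n)\le C\kappa$, which completes (2.7).

*Step 5: posterior means.* Let $\varepsilon=C\lambda^4/\sqrt n\ge\Delta$. Where $f\ge4\varepsilon^2$ we have $g\ge f/4$, so Lemma 2 and (3.3) give
$$|g'/g-f'/f|\le(|u'|+|u||f'|/f)/g\le C\lambda\varepsilon/\sqrt f .$$
At an observation with $f<4\varepsilon^2$, (3.3) bounds both $|g'/g|$ and $|f'/f|$ by $C\{\lambda+\log(4\varepsilon^2/f)\}^{1/2}\le C\lambda\varepsilon/\sqrt f$. This proves (2.8). $\square$

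4.2. *From the MLE to the regret.* Sample splitting makes the empirical distribution of the held-out means one of the priors against which we hedge.

PROOF OF THEOREM 1. Let $G'$ and $G''$ be the empirical distributions of the means in the two halves. Let $\widehat G$ and the rule $\widehat t$ be computed from the first half. Given the split and the first half of the data, the expected average loss on the second half is $R^*(G'')+r(\widehat t,G'')$. Since $EG''=G_n$,
$$ER^*(G'')\le ER(t^*_{G_n},G'')=R^*(G_n).$$
By Theorem 3, Lemma 1 and (3.2), the distances $d(\widehat G,G')$, $d(G',G_n)$ and $d(G'',G_n)$ are all at most $\varepsilon_n/3$ with probability at least $1-\eta_n$. On this event,
$$G''\in\mathscr B(\widehat G,\varepsilon_n)\subseteq\mathscr B(G_n,2\varepsilon_n),$$
so $r(\widehat t,G'')\le\Gamma(\widehat G,\varepsilon_n)\le\Gamma(G_n,2\varepsilon_n)$. Off this event, $r(\widehat t,G'')\le3$. Exchange the halves and average. $\square$

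**5. A matching lower bound.** When $G$ is spread out, the data can distinguish priors in a small $d$-ball by pooling evidence from distant locations. A least favorable $\Pi$ in (2.4) therefore does not directly give a lower bound. We draw from $\Pi$ independently in different regions and join the pieces by Lemma 3.

PROOF OF THEOREM 2. *Step 1: the random prior.* Let $\Gamma=\Gamma(G,\lambda^{-8}/\sqrt n)$. Choose $\Pi$ attaining (2.4) to within $e^{-\lambda^2}$, and let $\bar H=\int H\,\Pi(dH)$, which lies in the ball. The function
$$J(x)=\min_a\int r(a,x;H)\,\Pi(dH)\ge0$$
satisfies $\int J\ge\Gamma-\eta_n$.

Partition $\mathbb R$ into intervals $B_j$, $j\in\mathbb Z$, of length $b=\lambda^6$. Let $B_j^-$ and $B_j^+$ be $B_j$ shortened and lengthened by $T$ at each end. Averaging over translations of the partition shows that it can be chosen with
$$\sum_j\int_{B_j^-}J\ge(1-2/\lambda)\int J. \tag{5.1}$$
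The functions $\chi_j=(\sigma\sqrt{2\pi})^{-1}\int_{B_j}\gamma_y\,dy$ are positive and sum to one. Draw $H_j$ independently from $\Pi$, and set
$$\mu=\sum_j\chi_jH_j,\qquad Z=\mu(\mathbb R),\qquad\widetilde H=\mu/Z\in\mathscr G .$$
Here $0<Z<\infty$ because $\Pi$ has finite support.

Put $\varepsilon=\lambda^{-7}/\sqrt n$, $w=\sqrt{f_G}+\varepsilon$ and $v_j=f_{\chi_j(H_j-G)}$. Lemma 2 gives $\Delta(G,H_j)\le\varepsilon$. By (3.6), $|f_{\gamma_y(H_j-G)}(x)|\le C\gamma_y(x)\varepsilon w(x)$ for $|x-y|\le T$. Integrating in $y$, and using (3.5) for the remaining $y$, we obtain
$$\sum_j|v_j|\le C\varepsilon w,\qquad\int_{\mathbb R\setminus B_j^+}|v_j|\le\eta_n. \tag{5.2}$$

*Step 2: the random prior is near $G$.* Fix an interval $I$. Then $F_\mu(I)$ is the sum of the independent nonnegative variables $Y_j=F_{\chi_jH_j}(I)$, and its mean is $F_{\bar H}(I)$. Let $\kappa=\varepsilon\sqrt b=\lambda^{-4}/\sqrt n$ and $m_j=F_G(I\cap B_j^+)$. By (5.2), $Y_j$ ranges over an interval of length $l_j\le C\kappa(\sqrt{m_j}+\kappa)$. Therefore
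$$\operatorname{Var}Y_j\le\min(l_j^2,\,l_jEY_j)\le C\kappa^2(m_j+EY_j).$$
Also $\sum_jm_j\le2F_G(I)\le4F_{\bar H}(I)+4\kappa^2$. By Bernstein's inequality, with probability at least $1-\eta_n$,
$$|F_\mu(I)-F_{\bar H}(I)|\le C\lambda^2\kappa\big(\sqrt{F_{\bar H}(I)}+\kappa\big).$$
Lemma 1 gives $D(F_\mu,F_{\bar H})\le C/\sqrt n$. Hence, with probability at least $1-\eta_n$,
$$|Z-1|\le C/\sqrt n,\qquad d(\widetilde H,G)\le C/\sqrt n. \tag{5.3}$$

*Step 3: the data say little about one $H_j$.* Let $\mu_j=\mu-\chi_j(H_j-G)$, with total mass $Z_j$, and let $p_j=f_{\mu_j}/Z_j$. These do not depend on $H_j$. By (5.2), $|Z-Z_j|\le C\kappa$. So the event $\Omega_j=\{|Z_j-1|\le1/\lambda\}$ has probability at least $1-\eta_n$. In this step we fix all the $H_k$ and assume $\Omega_j$.

Let $\tau=\lambda^7\varepsilon^2$ and $N_j=\{x\in B_j^+:f_G(x)<\tau\}$. By (5.2), $f_{\mu_j}+|v_j|\le C\tau$ on $N_j$, while $f_{\mu_j}\ge f_G/2$ on $B_j^+\setminus N_j$. Define $\xi=v_j/f_{\mu_j}$ on $B_j^+\setminus N_j$ and $\xi=0$ elsewhere. Since $b\tau=1/(n\lambda)$,
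$$\int_{N_j}p_j\le\frac C{n\lambda},\quad|\xi|\le\frac C{\lambda^{7/2}},\quad\int\xi^2p_j\le\frac C{n\lambda^8},\quad\Big|\frac Z{Z_j}-1-\int\xi p_j\Big|\le\frac C{n\lambda}. \tag{5.4}$$

Let $\mathbb P$ and $\mathbb P_j$ be the laws of $n-1$ independent observations from $f_{\widetilde H}$ and $p_j$, respectively. Let $E_j$ be the event that none falls in $N_j$, so that $\mathbb P_j(E_j)\ge1-C/\lambda$. The function $p'=(Z_j/Z)(1+\xi)p_j1_{N_j^c}$ satisfies $\int(p'-f_{\widetilde H})_+\le\eta_n$ by (5.2). Its $(n-1)$-fold product thus exceeds $\mathbb P$ by a negligible mass at most. This product has density $\Lambda1_{E_j}$ with respect to $\mathbb P_j$, where
$$\log\Lambda=\sum_k\log(1+\xi(X_k))-(n-1)\log(Z/Z_j).$$
By (5.4), $\log\Lambda$ has $\mathbb P_j$-mean at least $-C/\lambda$. By Bernstein's inequality, it falls more than $1/\lambda$ below its mean with probability at most $\exp(-c\lambda^{5/2})$. So every statistic $0\le U\le1$ satisfies
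$$\int U\,d\mathbb P\ge(1-C/\lambda)\int_{E_j}U\,d\mathbb P_j-\eta_n. \tag{5.5}$$

*Step 4: adding the local regrets.* Given $\widetilde H$, draw $\theta_1,\dots,\theta_n$ independently from it. By (5.3), Lemma 1 and (3.2), $\boldsymbol\theta$ satisfies the constraint in (2.5) with probability at least $1-\eta_n$. Since $|r_{n,\boldsymbol\theta}|\le3$, it suffices to bound $Er_{n,\boldsymbol\theta}(\mathbf a)$ from below for every $\mathbf a$.

Let $t_i$ be the rule obtained from $a_i$ by fixing the other $n-1$ observations. As in [19], the inequality $E\{R^*(G_n)\mid\widetilde H\}\le R^*(\widetilde H)$ gives
$$Er_{n,\boldsymbol\theta}(\mathbf a)\ge\frac1n\sum_iEr(t_i,\widetilde H).$$
For a positive measure $\nu$, write
$$r_j(t,\nu)=\int_{B_j^-}\!\int r(a,x;\nu)\,t(da|x)\,dx,\qquad K_j(\nu)=\int_{B_j^-}\!\int e^{|x-\theta|}\varphi(x-\theta)\,\nu(d\theta)\,dx .$$
By (2.1), $0\le r_j(t,\nu)\le K_j(\nu)$ and $|r_j(t,\mu)-r_j(t,H_j)|\le2K_j(|\mu-H_j|)$. As measures, $E|\mu-H_j|\le2(1-\chi_j)\bar H$. For $x\in B_j^-$, either $|x-\theta|\ge T/2$ or $1-\chi_j(\theta)\le\eta_n$. Thus $\sum_jEK_j(|\mu-H_j|)\le\eta_n$, and
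$$Er(t_i,\widetilde H)\ge\sum_jE\frac{r_j(t_i,\mu)}Z\ge(1-C/\lambda)\sum_jE\,1_{\Omega_j}r_j(t_i,H_j)-\eta_n. \tag{5.6}$$

Apply (5.5) with $U=r_j(t_i,H_j)/K_j(H_j)$, and then integrate over $H_j$. None of $\Omega_j$, $E_j$ and $\mathbb P_j$ depends on $H_j$, and every rule satisfies $\int r_j(t,H)\,\Pi(dH)\ge\int_{B_j^-}J$. Therefore
$$E\,1_{\Omega_j}r_j(t_i,H_j)\ge(1-C/\lambda)\int_{B_j^-}J-\eta_nK_j(\bar H).$$
Since $\sum_jK_j(\bar H)\le3$, the theorem follows from (5.1) and (5.6). $\square$

**6. Discussion.** The logarithmic powers are crude, and the radius $\varepsilon_n$ is not intended for practical sample sizes. For squared error and light tails, [4, 9, 11] have sharper logarithmic factors. The proof of Theorem 1 works for any valid confidence ball. By Lemma 1, a ball around the empirical distribution of the training observations needs only radius $C\lambda/\sqrt n$.

The results are statistical. Problem (2.3) is convex in the rule, but its inner problem maximizes a convex function, and we do not claim an efficient algorithm for all losses. Theorem 3 uses the exact MLE through (4.1).

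The theory also covers i.i.d. means with law $G$. Averaging Theorem 1 bounds the excess risk over $R^*(G)$ by $\Gamma(G,3\varepsilon_n)+\eta_n$, and the proof of Theorem 2 already uses i.i.d. means.

## APPENDIX

We prove Theorems 4 and 5. Let $\Gamma^*(\varepsilon)=\sup_{G\in\mathscr G}\Gamma(G,\varepsilon)$. After rescaling the loss, Theorems 1 and 2 give
$$\tfrac12\Gamma^*(\lambda^{-8}/\sqrt n)-\eta_n\le\mathscr R_n\le\sup_{\boldsymbol\theta}r_{n,\boldsymbol\theta}(\widehat{\mathbf a})\le\Gamma^*(2\lambda^5/\sqrt n)+\eta_n. \tag{A.1}$$
It remains to evaluate $\Gamma^*(\varepsilon)$ for small $\varepsilon$.

For $G,H\in\mathscr G$, put $m_j=\int\theta^jd(H-G)=\int\mathrm{He}_j\,(f_H-f_G)$. Here $\mathrm{He}_j$ is the Hermite polynomial, which satisfies $\mathrm{He}_j'=j\,\mathrm{He}_{j-1}$ and $|\mathrm{He}_j(x)|\le2^j(|x|^j+j^{j/2})$. If $d(G,H)\le\varepsilon$, the distribution functions of $F_G$ and $F_H$ differ at $x$ by at most $C\varepsilon e^{-x^2/8}$. Integration by parts and $|m_j|\le2M^j$ then give
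$$|m_j|\le C^j\min(1,\varepsilon j^{j/2}),\qquad j\ge1. \tag{A.2}$$
Conversely, if $G$ has mean zero, then $f_G\ge e^{-M^2/2}\varphi$ by Jensen's inequality. By (3.2) and the Hermite expansion,
$$d^2(G,H)\le C\int(f_H-f_G)^2/\varphi=C\sum_jm_j^2/j!. \tag{A.3}$$
In particular, $d(G,H)\le C^kk^{-k/2}$ if $m_j=0$ for all $j<k$.

Using the rule $t_G^*$ in (2.3), we have, with $H$ ranging over the ball,
$$\Gamma(G,\varepsilon)\le\sup_Hr(t_G^*,H)\le2\sup_H\int\sup_a|h(a,x;H-G)|\,dx. \tag{A.4}$$
If $G=(G_++G_-)/2$ with $G_\pm$ in the ball, then (2.4) gives
$$2\Gamma(G,\varepsilon)\ge2R^*(G)-R^*(G_+)-R^*(G_-)=\int\min_a\{r(a,x;G_+)+r(a,x;G_-)\}\,dx. \tag{A.5}$$

LEMMA A.1. *Suppose that $\rho$ agrees on $[-2M,2M]$ with an entire function of order $\omega<\infty$, and let $0<\beta<\min(1,2/\omega)$. Then $\Gamma^*(\varepsilon)\le C\varepsilon^\beta$. Suppose also that, for some $q\ge2$ and all $u,v\in[-2M,2M]$,*
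$$0\le\rho(u)\le C|u|^q,\qquad\rho(v)\ge\rho(u)+\rho'(u)(v-u)+c|v-u|^q .$$
*Then $c\varepsilon^{q/(q-1)}\le\Gamma^*(\varepsilon)\le C\varepsilon^{\beta q/(q-1)}$.*

PROOF. Choose $\omega'$ with $\max(2,\omega)<\omega'<2/\beta$. For complex $\theta$, $|\varphi(x-\theta)|\le\sqrt{\varphi(x)}\,e^{3|\theta|^2/2}$. By Cauchy's estimate on $|\theta|=j^{1/\omega'}$, the $j$th Taylor coefficient of $\rho(a-\theta)\varphi(x-\theta)$ is at most $\sqrt{\varphi(x)}\,C^jj^{-j/\omega'}$. The same holds with $\rho'$ in place of $\rho$. By (A.2), $|m_j|\le C^j\varepsilon^\beta j^{\beta j/2}$. Summing over $j$,
$$|h(a,x;H-G)|+|\partial_ah(a,x;H-G)|\le C\varepsilon^\beta\sqrt{\varphi(x)}. \tag{A.6}$$
The first claim follows from (A.4).

Under the further assumptions, $\partial_ah(a,x;G)$ is nonpositive at $-M$ and nonnegative at $M$, so it vanishes at $a=t_G^*(x)$. At this $a$, uniform convexity, (A.6) and $f_H(x)\ge c\varphi(x)e^{-M|x|}$ give
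$$r(a,x;H)\le C|\partial_ah(a,x;H)|^{q/(q-1)}f_H(x)^{-1/(q-1)}\le C\varepsilon^{\beta q/(q-1)}e^{M|x|}.$$
Integrate this over $|x|\le M+3\sqrt{\log(1/\varepsilon)}$, and use $r\le Cf_H$ elsewhere. The resulting factor $\varepsilon^{-o(1)}$ is absorbed by starting with a slightly larger $\beta$.

For the lower bound, take $G_\pm=(1-\pi)\delta_0+\pi\delta_{\pm M}$ with $\pi=c\varepsilon$. By (A.3), both are within $\varepsilon$ of their average. Let $|x|\le1$. The difference $h(a,x;G_+)-h(0,x;G_+)$ is nonnegative for $a\le0$, and is at most $Ca^q-c\pi a$ for $0\le a\le M/2$. Hence $r(a,x;G_+)\ge c\pi^{q/(q-1)}$ for all $a\le0$. The same holds for $G_-$ and $a\ge0$. Apply (A.5). $\square$

PROOF OF THEOREM 4. For even $q$, apply Lemma A.1 with $\omega=0$, and then (A.1). For other $q$, put $k_\varepsilon=\log(1/\varepsilon)/\log\log(1/\varepsilon)$. It suffices to show that $\Gamma^*(\varepsilon)\asymp k_\varepsilon^{-q}$.

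On $[-M,M]$, the function $\theta\mapsto|a-\theta|^q\varphi(x-\theta)$ has $\lceil q\rceil-1$ derivatives, the last being Hölder with exponent $q+1-\lceil q\rceil$. Its norm in this class is at most $Ce^{-x^2/4}$. By Jackson's theorem, it is within $Ck^{-q}e^{-x^2/4}$ of a polynomial of degree $k$. This polynomial is bounded by $Ce^{-x^2/4}$ on $[-M,M]$, so its coefficients are at most $C^ke^{-x^2/4}$. By (A.2) and (A.4),
$$\Gamma^*(\varepsilon)\le Ck^{-q}+C^k\varepsilon k^{k/2}.$$
The choice $k=\lfloor k_\varepsilon\rfloor$ gives the upper bound.

For the lower bound, there is a real Schwartz function $\nu$ whose Fourier transform vanishes on $[-1,1]$ and which satisfies $\int|s|^q\nu'(s)\,ds\ne0$. Otherwise the Fourier transform of the derivative of $|s|^q$ would be supported in $[-1,1]$, hence by homogeneity at $0$, and $|s|^q$ would be a polynomial.

Let $p(s)\propto(1+s^2)^{-q-1}$ be a density, scale $\nu$ so that $|\nu|\le p$, and put $p_\pm=p\pm\nu$. Write $V(p)=\min_z\int|z-s|^qp(s)\,ds$. Since $p$ is symmetric and strictly unimodal, its only minimizer is $z=0$. This point is not a minimizer for $p_+$, because the derivative there is $\int|s|^q\nu'\ne0$. Therefore
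$$2V(p)>V(p_+)+V(p_-). \tag{A.7}$$

Let $k=\lceil3k_\varepsilon\rceil$, and let $G$ and $G_\pm$ be the laws of $M\sin(s/k)$ under $p$ and $p_\pm$. For $j\le k$, the frequencies of $\sin^j(s/k)$ lie in $[-1,1]$, so these priors share their first $k$ moments. By (A.3), $d(G,G_\pm)\le\varepsilon$ for small $\varepsilon$.

As $k\to\infty$, constant rules and dominated convergence give $\limsup(k/M)^qR^*(G_\pm)\le V(p_\pm)$. For each $x$, Fatou's lemma, applied along subsequences on which $kt_G^*(x)/M$ converges in $[-\infty,\infty]$, gives
$$\liminf\,(k/M)^q\min_ah(a,x;G)\ge\varphi(x)V(p).$$
A second application gives $\liminf(k/M)^qR^*(G)\ge V(p)$. By (A.5) and (A.7), $\Gamma^*(\varepsilon)\ge ck^{-q}$. $\square$

PROOF OF THEOREM 5. If $\omega<\infty$, Lemma A.1 and (A.1) give $\beta^*>0$. If also $\rho''>0$, the case $q=2$ of the lemma gives $\min(1,2/\omega)\le\beta^*\le1$. It remains to show that $0<\beta<\beta^*$ implies $\omega\le\max(2,2/\beta)$. Choose $\beta'\in(\beta,\beta^*)$. By (A.1) and monotonicity, $\Gamma^*(\varepsilon)\le\varepsilon^{2\beta'}$ for small $\varepsilon$.

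Let $G$ be uniform on $[-M,M]$, let $P_j$ be the Legendre polynomial of degree $j\ge1$, and let $G_\pm=\{1\pm P_j(\theta/M)\}G$. By (A.3), $d(G,G_\pm)\le C^jj^{-j/2}$. Put $a(x)=t_G^*(x)$. Since $\rho'(u)$ has the sign of $u$, we have $|a(x)|<M$ and $\partial_ah(a(x),x;G)=0$. Moreover, $a(x)\to\pm M$ as $x\to\pm\infty$, because the posterior concentrates at the endpoints. Define
$$b_j(x)=\partial_ah(a(x),x;G_+)=\int\rho'(a(x)-\theta)\varphi(x-\theta)P_j(\theta/M)\,G(d\theta).$$

The density of $G_+$ is bounded and $\rho'$ is monotone. So $\partial_ah(a,x;G_+)$ is bounded and Lipschitz on $|a|\le M+1$, uniformly in $x$ and $j$. The minimum of $h$ over all real $a$ is attained in $[-M,M]$. A gradient step from $a(x)$ thus shows that $r(a(x),x;G_+)\ge cb_j^2(x)$. The minimum in (A.5) is attained at $a(x)$, so
$$\int b_j^2(x)\,dx\le C\,\Gamma^*(C^jj^{-j/2})\le C^jj^{-\beta'j}.$$
Hence $\sum_jj^{\beta j}\int b_j^2<\infty$, and $|b_j(x)|\le C_xj^{-\beta j/2}$ for almost every $x$.

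The numbers $(2j+1)b_j(x)$ are the Legendre coefficients of $\theta\mapsto\rho'(a(x)-\theta)\varphi(x-\theta)$. Since $|P_j(z)|\le(2|z|+1)^j$ for complex $z$, this Legendre series defines an entire function of order at most $2/\beta$. Dividing by $\varphi(x-\theta)$ and integrating, we find that $\rho$ agrees on $[a(x)-M,a(x)+M]$ with an entire function of order at most $\max(2,2/\beta)$. Each of these intervals contains a neighborhood of $0$, so the entire function does not depend on $x$. Together the intervals cover $(-2M,2M)$, which completes the proof. $\square$
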